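\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sqf}{sf}
\DeclareMathOperator{\SL}{SL}

\title[Manin's conjecture for certain Fano threefolds]
{Pairs of binary quadratic forms and Manin's conjecture for certain Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11D45, 11P55, 14G05, 14J45}

\begin{document}

\begin{abstract}
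We prove the conjecture of Manin and Peyre for the blow-up of a smooth quadric
threefold over $\Q$ along two disjoint conics, under two hypotheses that hold for
almost all choices of coefficients. These varieties lie in family 3-10 of Mori and
Mukai. The proof also yields a sharp upper bound for the number of points in every
dyadic range of their three heights.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rational points on Fano threefolds}

This article gives an asymptotic formula for the number of rational points of
bounded height on a family of smooth Fano threefolds. Let $V\subset\PP^4$ be a
smooth quadric containing two disjoint smooth conics, all three defined over $\Q$.
The planes of the conics meet in a single point, which is not on $V$. So $V$ has
an equation
\begin{equation}\label{quadric}
z^2=Q_1(\bx)+R(\bx,\by)+Q_2(\by),\qquad \bx=(x_1,x_2),\quad \by=(y_1,y_2),
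\end{equation}
where $Q_1,Q_2$ are non-degenerate integral quadratic forms, $R$ is an integral
bilinear form, and the conics are cut out by $\bx=0$ and by $\by=0$. The blow-up
$X$ of $V$ along the conics is a Fano threefold of degree $26$ and Picard rank
$3$. It belongs to family 3-10 of Mori and Mukai \cite{MM}.

The maps $\bx$ and $\by$ make $X$ a conic bundle over $\PP^1\times\PP^1$, with
discriminant
\[
\Delta(\bs,\bt)=R(\bs,\bt)^2-4Q_1(\bs)Q_2(\bt).
\]
Represent the images of a point of $X(\Q)$ in $V$ and in $\PP^1\times\PP^1$ by
primitive integral vectors $(\bx,\by,z)$, $\bs$ and $\bt$. With $|\cdot|$ the
Euclidean norm,
\[
H=|(\bx,\by)|\,|\bs|\,|\bt|
\]
is an anticanonical height. Let $\mathcal{E}\subset X(\Q)$ be the thin set on which
$Q_1(\bs)$ or $Q_2(\bt)$ is a square (zero counts as a square), and let $N(B)$ be
the number of points of $X(\Q)\setminus\mathcal{E}$ with $H\le B$. The conjecture of
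Manin \cite{FMT}, as refined by Peyre \cite{Pey95,Pey03}, predicts that outside a
suitable thin set the count is asymptotic to $cB(\log B)^2$, with an explicit
constant $c$.

For smooth Fano threefolds, most known cases of the conjecture involve a large
group action; see \cite{BT,BBDG} and the recent preprint \cite{Eq}. The general
member of family 3-10 has finite automorphism group \cite{CPS}, so it is not of
this kind. Away from that setting, Le Boudec \cite{LB} found the order of
magnitude for a threefold of bidegree $(1,2)$ in $\PP^2\times\PP^2$, and Bonolis,
Browning and Huang \cite{BBH} proved the conjecture for certain threefolds of
bidegree $(1,2)$ in $\PP^1\times\PP^3$. Manin \cite{Man} gave lower bounds for Fano
threefolds after a field extension, and Tanimoto \cite{Tan} gave upper bounds for
those with a conic bundle. We know of no earlier asymptotic formula in family 3-10.

We make two hypotheses throughout.
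\begin{itemize}
\item[(A)] The quadric $V$ contains no line defined over $\Q$.
\item[(B)] The curve $\Delta=0$ contains no geometric fibre of either projection
$\PP^1\times\PP^1\to\PP^1$.
\end{itemize}

\begin{theorem}\label{main}
Let $\omega_v$ be the Tamagawa volume of $X(\Q_v)$ attached to $H$. As
$B\to\infty$,
\[
N(B)=(c+o(1))B(\log B)^2,\qquad
c=\frac16\,\omega_\infty\prod_p\Big(1-\frac1p\Big)^3\omega_p ,
\]
and $c$ is the constant predicted by Peyre.
\end{theorem}

Hypothesis (B) holds whenever the discriminant curve is smooth. Hypothesis (A)
holds if the right side of \eqref{quadric} is positive definite. For example, the
theorem applies to $z^2=x_1^2+x_2^2+x_1y_1+y_1^2+y_2^2$. Hypothesis (A) also holds
if an odd prime $p$ divides the determinant of \eqref{quadric} exactly once and
$V$ reduces to a cone over a non-split quadric surface. This event has density
$\gg1/p$, and $\sum 1/p$ diverges. Hence Theorem \ref{main} covers $100\%$ of the
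triples $(Q_1,R,Q_2)$, ordered by the size of their coefficients. We do not treat
the remaining triples, nor the twisted forms in which the two conics are conjugate.

The set $\mathcal{E}$ has to be removed. A smooth fibre above a point $\bs$ with
$Q_1(\bs)$ a non-zero square is a sextic del Pezzo surface of Picard rank $3$, and
by \cite{BT} it contributes $\gg B(\log B)^2$ points by itself.

Implied constants may depend on $Q_1,R,Q_2$ and on an arbitrarily small $\eps>0$.
We write $x\sim Y$ for $Y/2<x\le Y$.

\subsection{Points of bounded multi-height}

Let $N(S,T,Z)$ be the number of points of $X(\Q)\setminus\mathcal{E}$ with
$|\bs|\sim S$, $|\bt|\sim T$ and $|(\bx,\by)|\le Z$. Our asymptotic analysis fails
when $\log S$ is close to $\log T$. That range is controlled by the next result,
in which no logarithm is lost.

\begin{theorem}\label{upper}
For all $S,T\ge1$ and $Z>0$ we have $N(S,T,Z)\ll STZ$.
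\end{theorem}

\subsection{Outline of the article}

In section \ref{descent} we attach to each point a pair of binary quadratic forms.
The construction goes back to Gauss's study of binary forms represented by ternary
forms. Section \ref{quaternary} counts zeros of quaternary forms, uniformly in the
discriminant, by the delta method \cite{DFI,HB96}.

Theorem \ref{upper} is proved in section \ref{multi}. For $Z\ll ST$ it follows
from the fact that rational points on $V$ repel each other; repulsion was used for
upper bounds by McKinnon \cite{McK} and Tanimoto \cite{Tan}. The action of
$\SL_2(\Z)$ on pairs of forms reduces the general case to this one.

Theorem \ref{main} is proved in section \ref{asymptotic}. Once the smaller form of
the pair is fixed, the other is an isotropic vector in a lattice of rank $4$. Off
$\mathcal{E}$ this lattice has no short vectors, so the delta method applies as
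soon as $T\ge S^{1+\eta}$. The general plan, which combines uniform counts on
quadric surfaces with a sharp upper bound in a transitional range, is that of
Browning and Heath-Brown \cite{BHB}.

\section{Preliminaries}

\subsection{The torsor and Peyre's constant}\label{torsor}

Put $\bx=g\bs$ and $\by=h\bt$. Then $X$ is the quotient by $\mathbb{G}_m^3$ of the
variety $\mathcal{T}$ given by
\begin{equation}\label{T}
z^2=g^2Q_1(\bs)+ghR(\bs,\bt)+h^2Q_2(\bt),\qquad \bs,\ \bt,\ (g,h)\neq0 .
\end{equation}
We write $\mathcal{T}(\Z)$ and $\mathcal{T}(\Z_p)$ for the integral solutions with
$\bs$, $\bt$ and $(g,h)$ primitive. Each point of $X(\Q)$ has $8$ lifts to
$\mathcal{T}(\Z)$. Outside $\mathcal{E}$ we have $gh\ne0$.

Let $H_0,H_1,H_2$ be the hyperplane classes of $V$ and of the two factors $\PP^1$.
They form a basis of the geometric Picard group, so the Galois action is trivial,
and $-K_X=H_0+H_1+H_2$. Four families of curves cover $X$: the lines of $V$, the
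lines meeting the first conic, those meeting the second, and the fibres of the
conic bundle. Their degrees are $(1,1,1)$, $(1,0,1)$, $(1,1,0)$ and $(2,0,0)$. The
effective cone is therefore generated by $H_1$, $H_2$ and the exceptional classes
$H_0-H_1$, $H_0-H_2$. Thus Peyre's factor $\alpha(X)$ is the area of
\begin{equation}\label{polygon}
\{(a,b)\in\R_{\ge0}^2:\ 2a+b\le1,\ a+2b\le1\},
\end{equation}
which is $1/6$. This shows that $c$ is Peyre's constant.

The Leray form of \eqref{T} is homogeneous of degree $-K_X$. Integration along the
orbits of $\mathbb{G}_m^3$ gives the following standard facts (see \cite{Sal}). The
Leray measure of $\mathcal{T}(\Z_p)$ is $\sigma_p=(1-1/p)^3\omega_p$. The Leray
measure of
\begin{equation}\label{Omega}
\Omega=\{|\bs|\sim1,\ |\bt|\sim1,\ |(g\bs,h\bt)|\,|\bs|\,|\bt|\le1\}
\subset\mathcal{T}(\R)
\end{equation}
is $8(\log2)^2\omega_\infty$.

\subsection{Descent to pairs of forms}\label{descent}

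Let $[a,b,c]$ denote the form $a\xi_1^2+2b\xi_1\xi_2+c\xi_2^2$. A \emph{pair} above
$(\bs,\bt)\in\Z^2\times\Z^2$ consists of forms $f=[h,\rho,m]$ and $\varphi=[g,w,u]$
with integer entries such that
\begin{equation}\label{pair}
\rho^2-hm=Q_1(\bs),\qquad w^2-gu=Q_2(\bt),\qquad gm-2\rho w+hu=R(\bs,\bt).
\end{equation}
These equations are invariant under $(f,\varphi)\mapsto(f\circ\gamma,\varphi\circ\gamma)$
for $\gamma\in\SL_2$. A \emph{class} is an orbit of pairs under the substitutions
$\xi_1\mapsto\xi_1+j\xi_2$ with $j\in\Z$. The integers $g$, $h$ and $z=\rho g-wh$
depend only on the class. They satisfy the equation in \eqref{T}, because
\begin{multline}\label{identity}
z^2-g^2Q_1-ghR-h^2Q_2\\
=g^2(\rho^2-hm-Q_1)+gh(gm-2\rho w+hu-R)+h^2(w^2-gu-Q_2).
\end{multline}

Let $\nu$ be the multiplicative function with $\nu(p^e)=4p^{\lfloor e/2\rfloor}$.
An integer has at most $\nu(k)$ square roots modulo $k$, and
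$\sum_{k\le K}\nu(k)\ll K^{1+\eps}$.

\begin{lemma}\label{param}
Fix $\bs,\bt$ and $(g,h)\ne0$, and let $k=\gcd(g,h)$. If there is a pair with
leading coefficients $h,g$, then $k\mid\Delta(\bs,\bt)$. If $gh\ne0$, each
integer $z$ satisfying the equation in \eqref{T} comes from at most $\nu(k)$
classes, and from exactly one when $k=1$.
\end{lemma}

\begin{proof}
Modulo $k$ we have $(Q_1,Q_2,R)\equiv(\rho^2,w^2,-2\rho w)$, which gives the first
claim.

Let $k=1$. We can write $z=\rho g-wh$, uniquely up to
$(\rho,w)\mapsto(\rho+jh,w+jg)$. Reducing \eqref{T} modulo $h$ and modulo $g$ gives
integers $m,u$ satisfying the first two equations of \eqref{pair}. The third
follows from \eqref{identity}.

In general, pass to $f'=[h/k,\rho,km]$ and $\varphi'=[g/k,w,ku]$. The class of this
pair is determined by $z$. The classes giving rise to it correspond to the residues
$j$ modulo $k$ with $f'(j,1)\equiv\varphi'(j,1)\equiv0$. At each prime one of the
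two leading coefficients is a unit, so there are at most $\nu(k)$ such $j$.
\end{proof}

For $\lambda>0$ and $\theta\in\R$, put
\[
\gamma(\lambda,\theta)=
\begin{pmatrix}1&\theta\\0&1\end{pmatrix}
\begin{pmatrix}\lambda^{-1/2}&0\\0&\lambda^{1/2}\end{pmatrix},
\qquad
f\circ\gamma(\lambda,\theta)=[h/\lambda,\ \rho+\theta h,\ \lambda f(\theta,1)].
\]
Changing $\lambda$ by a bounded factor and $\theta$ by $O(1/\lambda)$ multiplies
$\gamma(\lambda,\theta)$ on the right by a bounded matrix. Let $\|\cdot\|$ be the
Euclidean norm of the three entries of a form.

\begin{lemma}\label{frames}
Let $(f,\varphi)$ be a pair with $|\bs|\ll S$, $|\bt|\ll T$ and $gh\neq0$.
\begin{enumerate}
\item If $\lambda=\max(|h|/S,|g|/T)$, there is $\theta$ such that
$\gamma=\gamma(\lambda,\theta)$ satisfies $\|f\circ\gamma\|\ll S$ and
$\|\varphi\circ\gamma\|\ll T$.
\item For any $\lambda$, the set of $\theta$ with
$\|f\circ\gamma(\lambda,\theta)\|\ll S$ is covered by $O((\lambda S/|h|)^{1/2})$
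intervals of length $1/\lambda$. The same holds for $\varphi,T,g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By symmetry let $\lambda=|h|/S$, and take $\theta=-\rho/h$. Then
$f\circ\gamma=\pm[S,0,-Q_1(\bs)/S]$ and $\varphi\circ\gamma=[g/\lambda,-z/h,u']$.
We have $z/h\ll T$ by \eqref{T}, and $u'\ll T$ by the last equation of \eqref{pair}.

(2) The set is empty unless $|h|\ll\lambda S$. The condition
$f(\theta,1)\ll S/\lambda$ confines $\theta$ to two intervals of length
$O((S/(\lambda|h|))^{1/2})$.
\end{proof}

We record two elementary facts. First, a convex subset of $\R^2$ of area $A$,
symmetric about $0$, contains $O(1+A)$ primitive vectors. Second, let $\sqf(n)$ be
the squarefree part of $|n|$. A fixed non-degenerate integral binary quadratic form
$q$ takes each non-zero value $O(S^\eps)$ times on $|\bs|\le S$, so
\begin{equation}\label{sf}
\sum_{|\bs|\le S,\ q(\bs)\ne0}\sqf(q(\bs))^{-1/2}\ll S^{1+\eps}.
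\end{equation}

\subsection{Zeros of quaternary forms}\label{quaternary}

Let $F$ be a quadratic form on a Euclidean space of dimension $4$. Suppose that its
polar form $b$ has three eigenvalues of absolute value $\asymp1$ and one which is
$O(1)$. Let $\Lambda$ be a lattice of covolume $\dd$ on which $F$ takes integer
values, and whose non-zero vectors have length $\gg1$. Suppose that
$D=\det(b|_\Lambda)$ is not a square.

Let $\mu_v$ be the Leray measures on $F=0$ in some basis of $\Lambda\otimes\Q$, and
put $\Lambda_p=\Lambda\otimes\Z_p$. By the product formula, the main term below is
unchanged if we change the basis or multiply $F$ by a non-zero rational number.
From now on $C$ denotes an absolute constant, not always the same.

\begin{lemma}\label{delta}
Let $P\ge1$ and $T\ge\max(\dd,2)$. Let $W$ be smooth, supported in $|\by|\ll1$, with
derivatives of order $j$ bounded by $O_j(P^j)$. Then
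\[
\sum_{\by\in\Lambda,\ F(\by)=0}W(\by/T)
=\int W(\by/T)\,d\mu_\infty\prod_p\mu_p(\Lambda_p)
+O\bigg(P^CT^{3/2+\eps}\Big(\frac{\dd}{\sqf(D)}\Big)^{1/2}\bigg).
\]
\end{lemma}

\begin{proof}
Write $|D|=D_0D_1^2$ with $D_0=\sqf(D)$. Put $\vartheta=|D|/\dd^2$, which is the
order of the fourth eigenvalue, and $K=D_1\vartheta^{-1/2}=\dd D_0^{-1/2}\gg1$. In
this proof $\lesssim$ hides factors $P^CT^\eps$.

We use the function $\mathfrak{h}$ of \cite[Theorem 1, Lemmas 5 and 9]{HB96}. The
indicator function of $n=0$ is
\[
(1+O_M(T^{-M}))\,T^{-2}\sum_{q\ge1}\ \sum_{a\in(\Z/q\Z)^\times}
e(an/q)\,\mathfrak{h}(q/T,n/T^2).
\]
For $y\ll1$, the function $\mathfrak{h}(r,y)$ vanishes unless $r\ll1$, and
\[
\partial_r^i\partial_y^j\mathfrak{h}(r,y)
\ll_{i,j,M} r^{-1-i-j}\big(r^M+\min(1,(r/|y|)^M)\big).
\]
Also $\int U(y)\mathfrak{h}(r,y)\,dy=U(0)+O(r)$ for a fixed test function $U$. By
Poisson summation, our sum is $(1+O_M(T^{-M}))T^2\dd^{-1}\Sigma$, where
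\begin{gather*}
\Sigma=\sum_{\bc\in\Lambda^*}\sum_{q\ll T}q^{-4}S_q(\bc)I(q/T,\bc),\qquad
S_q(\bc)=\sum_{a\in(\Z/q\Z)^\times}\ \sum_{\by\in\Lambda/q\Lambda}
e\Big(\frac{aF(\by)+\bc\cdot\by}{q}\Big),\\
I(r,\bc)=\int W(\by)\,\mathfrak{h}(r,F(\by))\,e(-\bc\cdot\by/r)\,d\by .
\end{gather*}
We must evaluate $\Sigma$ with an error $\lesssim K(\dd/T)^{1/2}$.

\emph{The integrals.} Take $U=1$ on a large fixed interval, and let $p_r$ be the
Fourier transform of $U\mathfrak{h}(r,\cdot)$. Then
$p_r(\alpha)\ll_M(1+r|\alpha|)^{-M}$ and $p_r(\alpha)=1+O(r+r|\alpha|)$. The
integral $\int W(\by)e(\alpha F(\by)-\mathbf{u}\cdot\by)\,d\by$ is
$\lesssim\vartheta^{-1/2}(1+|\alpha|)^{-2}$ by the Fresnel formula. It is
$\lesssim|\mathbf{u}|^{-20}$ when $|\mathbf{u}|/(1+|\alpha|)$ is large, by
integration by parts. Therefore
\begin{equation}\label{I}
I(r,\bc),\ r\partial_rI(r,\bc)\lesssim
\vartheta^{-1/2}(1+|\bc|/r)^{-1}(1+|\bc|)^{-10}.
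\end{equation}
For the derivative, substitute $\by\mapsto r\by$ before differentiating, which
produces integrals of the same type. Similarly
$I(r,0)-I_0\lesssim\vartheta^{-1/2}r$ for $r\ge1/T$, where
$I_0\lesssim\vartheta^{-1/2}$ is the singular integral.

\emph{The exponential sums.} The sum $S_q(\bc)$ is multiplicative in $q$. Let
$F^*(\bc)=Db^{-1}(\bc,\bc)\in\Z$. For $q$ prime to $2D$ we have
$S_q(\bc)=q^2(\frac Dq)c_q(F^*(\bc))$, where $c_q$ is Ramanujan's sum. For every $q$,
\[
S_q(\bc)\ll D_1q^3 .
\]
To see this, let $q=p^e$ with $p$ odd. Diagonalize $F$ over $\Z_p$, with
coefficients of valuations $v_i$, and put $n=\sum\min(e,v_i)\le v_p(D)$. The sum
over $\by$ is either $0$ or a constant of modulus $p^{2e+n/2}$ times
$(\frac ap)^ne(\bar aj/p^e)$, for some integer $j$. The sum over $a$ is at most
$p^e$, and at most $p^{e-1/2}$ if $n$ is odd. For $p=2$, Cauchy's inequality gives
the bound $2^{3e+v_2(D)/2}$.

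\emph{Terms with $F^*(\bc)\neq0$.} Factor $q$ into a part prime to $2D$ and a part
dividing $(2D)^\infty$. This gives
$\sum_{q\ll T}q^{-3}|S_q(\bc)|\lesssim D_1(1+|\bc|)$. The successive minima of
$\Lambda^*$ are $O(1)$ and have product $\asymp1/\dd$. So there are
$O(\dd(Y+Y^4))$ non-zero $\bc$ with $|\bc|\le Y$, and all have $|\bc|\gg1/\dd$. By
\eqref{I}, these terms contribute $\lesssim K\dd/T$.

\emph{Terms with $F^*(\bc)=0$.} The same factorization and the P\'olya--Vinogradov
inequality give
\begin{equation}\label{PV}
\sum_{q\le Y}q^{-3}S_q(\bc)\ll D_1D_0^{1/2}(YT)^\eps .
\end{equation}
By partial summation, each non-zero $\bc$ contributes
$\lesssim\dd T^{-1}|\bc|^{-1}(1+|\bc|)^{-10}$.

To count these vectors, put $\by=b^{-1}\bc$. The form $b$ is integral on
$\Lambda+\Z\by$, so $D_1\by\in\Lambda$. In an orthonormal eigenbasis of $b$, divide
each coordinate of $\bc$ by the square root of the absolute value of the
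corresponding eigenvalue. The result lies on a fixed cone and has length
$\asymp|\bc|$. In particular $1/D_1\ll|\by|\ll\vartheta^{-1/2}|\bc|$, so
$|\bc|\gg1/K$. Since $D$ is not a square, two independent zeros $\bc,\bc'$ of $F^*$
are not orthogonal, so $|b^{-1}(\bc,\bc')|\ge1/D_1$. If both have length at most
$Y$, their rescaled directions are thus $\gg(D_1Y^2)^{-1/2}$ apart. Hence there are
$O(1+D_1Y^2)$ primitive zeros of length at most $Y$. The sum of
$|\bc|^{-1}(1+|\bc|)^{-10}$ over all non-zero zeros is therefore $\lesssim K$, and
these terms also contribute $\lesssim K\dd/T$.

Finally let $\bc=0$ and $Y=(\dd T)^{1/2}$. For $q\le Y$, replacing $I(q/T,0)$ by
$I_0$ costs $\lesssim KY/T$. By \eqref{I} and \eqref{PV}, the terms $q>Y$ contribute
$\lesssim\dd/Y$, both to $\Sigma$ and to $I_0\sum_qq^{-4}S_q(0)$. This last
expression gives the stated main term.
\end{proof}

\section{Points of bounded multi-height}\label{multi}

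\subsection{Proof of Theorem \ref{upper}}

Fix $S$ and $T$. In this section $\bs,\bt$ are primitive, with $|\bs|\sim S$ and
$|\bt|\sim T$.

\begin{lemma}\label{packing}
Let $p$ be a prime or $1$, and let $\kappa\ll1/p$. The number of points of
$\mathcal{T}(\Z)$ with $0<|g|\le\kappa T$, $0<|h|\le\kappa S$ and
$p\mid\Delta(\bs,\bt)$ is $O(\kappa S^2T^2/p)$.
\end{lemma}

\begin{proof}
Restrict to $|g|\sim G_1$ and $|h|\sim G_2$, and suppose by symmetry that
$\delta=G_2T/(G_1S)\le1$. The vector $\bv=(g\bs,h\bt,z)$ is a primitive zero of the
quadratic form $\mathcal{Q}$ defining $V$, and $|\bv|\asymp G_1S$. Fix $g$ and $h$.
Put $r=p$ if $\gcd(p,gh)=1$ and $r=1$ otherwise, and let $q=|gh|r$.

The point $\bv$ lies on one conic modulo $g$, on the other modulo $h$, and on the
surface $V\cap\{\Delta(\bx,\by)=0\}$ modulo $r$. So it has $O(\psi(g)\psi(h)r^2)$
possible images in $\PP^4(\Z/q\Z)$, where $\psi(n)=|n|\prod_{\ell\mid n}(1+1/\ell)$,
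the product being over primes.

Suppose that independent vectors $\bv,\bv'$ have the same image, say
$\bv'\equiv a\bv$ with $a$ prime to $q$. Let $\mathcal{B}$ be the polar form of
$\mathcal{Q}$. Since $\mathcal{Q}(\bv'-a\bv)=-a\mathcal{B}(\bv,\bv')$, we have
$q^2\mid\mathcal{B}(\bv,\bv')$. By (A), $\mathcal{B}(\bv,\bv')\ne0$. The same identity
for the unit vectors $\hat\bv,\hat\bv'$ now gives
\[
q^2\le|\mathcal{B}(\bv,\bv')|\ll(G_1S)^2|\hat\bv-\hat\bv'|^2 .
\]
The unit zeros of $\mathcal{Q}$ form a compact manifold of dimension $3$. Its part
where $|\by|\ll\delta$ has volume $O(\delta^2)$, because the conic $\by=0$ is
smooth. Since $G_1p\ll T$, we have $q/(G_1S)\ll\delta$. Each image therefore
accounts for $O(\delta^2(G_1S/q)^3)$ points.

Now sum over $g$ and $h$. When $r=p$ the factor $r^2/r^3$ saves $p$. Otherwise the
condition $p\mid gh$ does so. The total is
\[
\ll G_2ST^2/p\le ST(G_1G_2ST)^{1/2}/p .
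\]
Summing over dyadic $G_1\ll\kappa T$ and $G_2\ll\kappa S$ proves the lemma.
\end{proof}

Let $M(\kappa)$ be the number of classes, above all $(\bs,\bt)$, with
$0<|g|\le\kappa T$ and $0<|h|\le\kappa S$. Sort them by $k=\gcd(g,h)$ and divide
$(g,h,z)$ by $k$. Let $P^+(k)$ be the largest prime factor of $k$, with $P^+(1)=1$.
For $\kappa\ll1$, Lemmas \ref{param} and \ref{packing} give
\begin{equation}\label{M}
M(\kappa)\ll\kappa S^2T^2\sum_{k\ge1}\frac{\nu(k)}{kP^+(k)}\ll\kappa S^2T^2 ,
\end{equation}
since the terms with $P^+(k)=p$ add up to $O(p^{-2}(\log 2p)^{C})$.

Put $\kappa=Z/(ST)$. The points counted by $N(S,T,Z)$ have $|g|\le2\kappa T$ and
$|h|\le2\kappa S$. So \eqref{M} proves the theorem when $\kappa\le1$.

Let $\kappa>1$. Attach to a point a pair $(f,\varphi)$ by Lemma \ref{param} and a
matrix $\gamma$ by Lemma \ref{frames}(1). Then
$|\gamma^{-1}\mathbf{e}_1|^2\le2\kappa$, where $\mathbf{e}_1=(1,0)$. By reduction
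theory,
\[
\gamma\in\sigma\,\gamma(\lambda,\theta)\,\mathrm{SO}_2(\R),\qquad
\sigma\in\SL_2(\Z),\quad\lambda\le2 .
\]
We may choose $\sigma$ so that $(f',\varphi')=(f\circ\sigma,\varphi\circ\sigma)$ is
a representative of its class fixed in advance. We have
$\|f'\circ\gamma(\lambda,\theta)\|\ll S$ and
$\|\varphi'\circ\gamma(\lambda,\theta)\|\ll T$. The leading coefficients $h',g'$ are
non-zero, because neither $Q_1(\bs)$ nor $Q_2(\bt)$ is a square. They satisfy
$\kappa':=\max(|h'|/S,|g'|/T)\ll\lambda$.

Suppose that $(f',\varphi')$ is given. Apply Lemma \ref{frames}(2) in each dyadic
range of $\lambda$. Up to bounded factors on the right, there are
$O(\kappa'^{-1/2})$ possibilities for $\gamma(\lambda,\theta)$. The class of
$(f,\varphi)$ is determined by the primitive vector $\sigma^{-1}\mathbf{e}_1$. This
vector satisfies $|\gamma(\lambda,\theta)^{-1}\sigma^{-1}\mathbf{e}_1|^2\le2\kappa$,
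so it has $O(\kappa)$ possible values in each case. Summing over dyadic
$\kappa'\ll1$ and using \eqref{M}, we obtain
\[
N(S,T,Z)\ll\kappa\sum_{\kappa'}\kappa'^{-1/2}M(\kappa')\ll\kappa S^2T^2=STZ .
\]
This proves Theorem \ref{upper}.

\subsection{Points of the thin set}

We shall also need a rough bound on part of $\mathcal{E}$.

\begin{lemma}\label{thin}
Let $Z\ge1$. The number of points of $\mathcal{T}(\Z)$ with $|\bs|\sim S$,
$|\bt|\sim T$, $|(g\bs,h\bt)|\le Z$ and $g\ne0$, such that $Q_2(\bt)$ is a square
and $Q_1(\bs)$ is not, is $O((STZ)^\eps(S^2T+SZ))$.
\end{lemma}

\begin{proof}
There are $O(T)$ possible $\bt$. We have $h\neq0$. We also have
$\Delta(\bs,\bt)\ne0$, since otherwise $Q_2(\bt)=R(\bs,\bt)=0$ and
$z^2=g^2Q_1(\bs)$.

The form $\varphi$ has a rational zero. So $(f,\varphi)$ is $\SL_2(\Z)$-equivalent to
a pair $(f',\varphi')$ with $g'=0$ and $0\le\rho'<|h'|$. By Lemma \ref{param},
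$h'\mid\Delta(\bs,\bt)$. The pair is determined by $h'$, $\rho'$ and the sign of
$w'$. Since $\rho'^2\equiv Q_1(\bs)$ modulo $h'$, there are
$O((ST)^\eps|Q_1(\bs)|^{1/2}\sqf(Q_1(\bs))^{-1/2})$ such pairs above $(\bs,\bt)$.

The point is recovered from a primitive vector $\bv$ with $f'(\bv)=h\ll Z/T$ and
$\varphi'(\bv)=g$. The resultant of $f'$ and $\varphi'$ is $\Delta(\bs,\bt)\neq0$, so
$|\bv|\ll(STZ)^C$. Hence $\bv$ lies in one of $O(\log 2STZ)$ symmetric convex sets
of area $O(ZT^{-1}|Q_1(\bs)|^{-1/2})$. The lemma follows from \eqref{sf}.
\end{proof}

\section{Rational points on the threefolds}\label{asymptotic}

\subsection{A family of lattices}\label{lattices}

Fix a primitive $\bs$ and an integer $h\ne0$. Equation \eqref{T} defines a quadric
cone in the variables $(g,z,\bt)$, and we let $\mu_v$ be its Leray measures. Choose
$f=[h,\rho,m]$ with $\rho^2-hm=Q_1(\bs)$ and $0\le\rho<|h|$. Put
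\begin{gather*}
F=w^2-gu-Q_2(\bt),\qquad \ell=gm-2\rho w+hu-R(\bs,\bt),\\
\Lambda=\{(g,w,u,\bt)\in\Z^5:\ \ell=0\}.
\end{gather*}
By (B), the forms $Q_1(\bs)$ and $R(\bs,\cdot)$ have no common zero in $\PP^1$. So
the content $n$ of $\ell$ is $O(1)$.

We identify $\Lambda$ with its image under $(g,w,u,\bt)\mapsto(g,\rho g-wh,\bt)$,
which has index $h^2/n$ in $\Z^4$. By \eqref{identity}, the equation of the cone
becomes $h^2F=0$. Thus $\mu_p$ is $|n|_p^{-1}$ times the Leray measure of $F$ in a
basis of $\Lambda$.

The determinant of the polar form of $F$ on $\Lambda$ is $D(\bs)/n^2$, where
\[
D(\bs)=-2\det(M_2)\big(2Q_1(\bs)-M_2^{-1}[R(\bs,\cdot)]\big)
\]
and $M_2$ is the Hessian matrix of $Q_2$. The binary form $D$ is non-degenerate,
because it is proportional to a Schur complement of the Hessian of $Q_1+R+Q_2$.

Call $\bs$ \emph{admissible} if it is primitive and neither $Q_1(\bs)$ nor $D(\bs)$
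is a square. For such $\bs$, let $\chi$ and $\chi'$ be the Kronecker symbols of
$4Q_1(\bs)$ and $4D(\bs)$. If $D(\bs)$ is a non-zero square, the cone has no
non-zero rational point, since otherwise $V$ would contain a rational line.

Let $\bs$ be admissible and let $\gamma\in\SL_2(\R)$. Give $\R^5$ the norm
$(\|[g,w,u]\circ\gamma\|^2+|\bt|^2)^{1/2}$. Then $\Lambda$ satisfies the hypotheses
of section \ref{quaternary}, uniformly in $\bs$, $f$ and $\gamma$. The condition on
the eigenvalues follows from interlacing. A sufficiently short vector of $\Lambda$
has $\bt=0$ and $F=0$, so that $z^2=g^2Q_1(\bs)$, and it is therefore zero. Finally,
\begin{equation}\label{covol}
S\ll\dd\ll S+\|f\circ\gamma\|\qquad\text{if }|\bs|\asymp S .
\end{equation}
The lower bound follows from (B) and $\|f\circ\gamma\|^2\gg|Q_1(\bs)|$.

\begin{lemma}\label{local}
We have $\mu_p(\Lambda_p)=1+O(1/p)$, and the subsets of $\Lambda_p$ where $p\mid g$
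and where $p\mid\bt$ have measure $O(1/p)$. If $p\nmid Q_1(\bs)D(\bs)$, then
$\mu_p(\Lambda_p)=1+\chi'(p)/p+O(p^{-2})$, and the subset where $p\mid\bt$ has
measure $O(p^{-2})$.
\end{lemma}

\begin{proof}
The lattice $\Lambda$ is a primitive hyperplane in a fixed non-degenerate lattice.
So the radical of its polar form modulo $q$ has $O(q)$ elements. Cauchy's inequality
gives $S_q(0)\ll q^{7/2}$, and hence $\mu_p(\Lambda_p)\ll1$. We may therefore assume
that $p$ is large.

Then $F$ has rank at least $3$ on $\Lambda/p\Lambda$. It has
$p^3+\chi'(p)p^2+O(p)$ non-singular zeros, and each carries measure $p^{-3}$. The
zeros with singular reduction have measure $O(1/p)$, as one sees by splitting off a
unimodular ternary form. If the rank is $4$, their measure is
$p^{-2}\mu_p(\Lambda_p)$.

Each of the conditions $g=0$ and $\bt=0$ defines a proper subspace of
$\Lambda/p\Lambda$; for $g$ this uses (B). Such a subspace contains $O(p^2)$ zeros.
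If $p\nmid Q_1(\bs)$, the subspace $\bt=0$ is a non-degenerate plane, and it contains
$O(p)$ zeros.
\end{proof}

Let $\beta_p(\bs,h)$ be the $\mu_p$-measure of the set of $(g,z,\bt)\in\Z_p^4$ with
$\bt$ and $(g,h)$ primitive. It depends on $h$ only through $e=v_p(h)$. As in
Lemma \ref{param}, this set is partitioned among the lattices $\Lambda_p$ attached to
the square roots $\rho$ of $Q_1(\bs)$ modulo $p^e$. So Lemma \ref{local} gives
\begin{equation}\label{beta1}
\beta_p(\bs,1)=1+O(1/p),\qquad\beta_p(\bs,p^e)\ll p^{\lfloor e/2\rfloor}.
\end{equation}
If $p\nmid Q_1(\bs)D(\bs)$ and $e\ge1$, it gives
\begin{equation}\label{beta2}
\beta_p(\bs,1)=1+\chi'(p)/p+O(p^{-2}),\qquad\beta_p(\bs,p^e)=1+\chi(p)+O(1/p).
\end{equation}
Put $\beta(\bs,h)=\prod_p\beta_p(\bs,h)$. It follows that
\begin{equation}\label{series}
\sum_{h\ge1}\beta(\bs,h)h^{-\xi}=L(1,\chi')\,\zeta(\xi)\,L(\xi,\chi)\,E(\xi),
\end{equation}
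where $E$ is holomorphic and $O(|\bs|^\eps)$ for $\Re\xi\ge3/4$. The residue at
$\xi=1$ is
\[
\fS(\bs)=\prod_p\fS_p(\bs),\qquad\fS_p(\bs)=\int_{\Z_p}\beta_p(\bs,h)\,dh .
\]

Heath-Brown \cite[Theorem 2]{HB95} showed that the sum of $|L(3/4+iy,\chi_0)|^4$ over
real primitive characters $\chi_0$ of conductor at most $Y$ is
$O(Y^{1+\eps}(1+|y|))$. A character of conductor $d$ induces $\chi$ for
$O(S^{1+\eps}d^{-1/2})$ vectors with $|\bs|\ll S$. Summing over admissible vectors,
we get
\begin{equation}\label{fourth}
\sum_{|\bs|\ll S}|L(3/4+iy,\chi)|^4\ll S^{2+\eps}(1+|y|),
\end{equation}
and the same holds for $\chi'$.

\begin{lemma}\label{mean}
Let $\Psi$ be continuous and compactly supported on $\R^2$. As $S\to\infty$,
\[
S^{-2}\sum_{\bs\ \mathrm{admissible}}\fS(\bs)\Psi(\bs/S)\longrightarrow
\int\Psi\cdot\prod_p\sigma_p .
\]
\end{lemma}

\begin{proof}
On the primitive vectors of $\Z_p^2$, the function $\fS_p$ is bounded, is continuous
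away from $D(\bs)=0$, and has integral $\sigma_p$. Only $O(S)$ primitive vectors with
$|\bs|\ll S$ are inadmissible. So if $\fS$ is replaced by $\prod_{p\le Y}\fS_p$, the
limit is $\int\Psi\prod_{p\le Y}\sigma_p\prod_{p>Y}(1-p^{-2})$. It remains to show
that the mean error caused by this truncation tends to $0$ when $S\to\infty$ and
then $Y\to\infty$.

By \eqref{beta1} and \eqref{beta2}, $\fS(\bs)=L(1,\chi)L(1,\chi')\prod_p(1+a_p)$,
where $a_p\ll1/p$ if $p\mid Q_1(\bs)D(\bs)$ and $a_p\ll p^{-2}$ otherwise. By
H\"older's inequality, it suffices to approximate each of the three factors by its
truncation in fourth mean.

For the last factor, expand the product. The divisors $d>S^{1/4}$ of
$Q_1(\bs)D(\bs)$ contribute $O(S^{-1/4+\eps})$. A squarefree $d\le S$ divides
$Q_1(\bs)D(\bs)$ for a proportion $O(d^{-1+\eps})$ of the vectors. So the mean fourth
power of the error is $O(Y^{-1/2})+o(1)$.

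For $L(1,\chi)$, put $U=S^{1/10}$. Mellin inversion and \eqref{fourth} show that
$L(1,\chi)-\sum_d\chi(d)e^{-d/U}/d$ tends to $0$ in fourth mean. The integers $d$
with $P^+(d)\le Y$ give the truncated product, up to $o(1)$. Expand the fourth power
of the remaining sum and, by positivity, sum over all $\bs$ in a square of side
$O(S)$. The function $\bs\mapsto\chi(d)$ has period $d$. It has mean zero unless
$\sqf(d)$ divides a fixed integer, because a non-degenerate binary form over
$\mathbb{F}_p$ takes all non-zero values equally often. The mean fourth power is thus
$O(Y^{-1}+U^{4+\eps}/S)$. The same argument applies to $\chi'$.
\end{proof}

\subsection{The unbalanced range}

Fix $\eta>0$ and a smooth function $W\ge0$ of $(\bs,\bt,g,h)$, compactly supported in
$(\R^2\setminus\{0\})^3$. Constants may now depend on $\eta$ and $W$. Put $Z=B/(ST)$
and $\kappa=Z/(ST)$, so that $B=\kappa S^2T^2$. Define
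\[
N_W=\sum W\Big(\frac\bs S,\frac\bt T,\frac g{\kappa T},\frac h{\kappa S}\Big),
\]
where the sum is over the points of $\mathcal{T}(\Z)$ not lying above $\mathcal{E}$.
Let $J(W)$ be the Leray integral of $W$ over $\mathcal{T}(\R)$.

\begin{proposition}\label{prop}
If $S$, $T/S$ and $\kappa S$ are all at least $B^\eta$, then
\[
N_W=\Big(J(W)\prod_p\sigma_p+o(1)\Big)B
\]
as $B\to\infty$, uniformly in $S$ and $T$.
\end{proposition}

\begin{proof}
Let $P$ be a power of $B$ whose exponent is positive and small in terms of $\eta$.
For large $B$, only admissible $\bs$ contribute. By Lemma \ref{param}, $N_W$ is a sum
over $(\bs,f)$ of weighted counts of zeros of $F$ in $\Lambda$, subject to $\bt$ and
$(g,h)$ being primitive. For each $\bs$ there are $O(Y^{1+\eps})$ forms $f$ with
$|h|\le Y$.

\emph{Step 1: small $h$.} Suppose that $|h|\sim\delta\kappa S$ with $\delta\ll1/P$.
The support of $W$ forces $|g|\asymp\kappa T$. By Lemma \ref{frames}, for each
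$(\bs,f)$ there are $O(\delta^{-1/2})$ matrices $\gamma$ with
$\|f\circ\gamma\|\ll S$ such that every vector counted has norm $O(T)$ for one of
them. Apply Lemma \ref{delta} to a fixed majorant of a ball. The singular integral is
bounded, since three eigenvalues have absolute value $\asymp1$. By \eqref{covol} and
Lemma \ref{local}, each $\gamma$ accounts for $O(B^\eps T^2\sqf(D(\bs))^{-1/2})$
vectors. By \eqref{sf}, the total is $O(\delta^{1/2}B^{1+\eps})$.

At a cost of $O(B^{1+\eps}P^{-1/2})$, we may therefore multiply $W$ by
$\upsilon(Ph/(\kappa S))$. Here $\upsilon:\R\to[0,1]$ is smooth, vanishes on
$[-1/2,1/2]$, and equals $1$ outside $[-1,1]$. Now $|h|>1$, so $g\neq0$. By
Lemma \ref{thin}, we may also allow $Q_2(\bt)$ to be a square, at a cost of
$O(B^{1+\eps}S/T)$.

\emph{Step 2: coprimality.} We replace the two primitivity conditions by the weight
\[
\sum_{d\mid\bt,\ d\le P}\mu(d)\sum_{k\mid\gcd(g,h),\ k\le P}\mu(k)\ll B^\eps .
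\]
This is exact unless the content of $\bt$ or $\gcd(g,h)$ exceeds $P$. We count the
vectors where that happens.

For given $(\bs,f)$, there are $O(T^{1+\eps})$ vectors with $g=0$, since then
$w^2=Q_2(\bt)$. There are $O(T)$ vectors with $\Delta(\bs,\bt)=0$, since they lie on
at most two singular conics, each having at most one rational point by (A). These two
cases contribute $O(B^{1+\eps}S/T)$ in all.

For the other vectors, let $k=\gcd(g,h)\sim K_1$, and write $\bt=d\bt'$ with $\bt'$
primitive and $d\sim K_2$. Put $(g',h',z')=(g,h,z)/k$. By Lemma \ref{param}, each
tuple $(\bs,\bt,g',h',z')$ arises $O(B^\eps K_1^{1/2})$ times. With $e=\gcd(g',d)$,
we obtain a point
\[
(\bs,\bt',g'/e,h'd/e,z'/e)\in\mathcal{T}(\Z),
\]
for which $|(\bx,\by)|\ll Z/(K_1e)$. Given $e$, this point arises from $O(B^\eps)$
tuples. By Theorem \ref{upper} and Lemma \ref{thin}, the number of vectors is
\[
\ll B^\eps K_1^{1/2}\sum_{e\le K_2}
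\Big(\frac{STZ}{K_1K_2e}+\frac{S^2T}{K_2}+\frac{SZ}{K_1e}\Big)
\ll B^{1+\eps}\Big(\frac1{P^{1/2}}+\frac ST\Big).
\]
Here we used $\max(K_1,K_2)>P$ and $K_1\ll Z/T$.

\emph{Step 3: the delta method.} Fix $(\bs,f)$ and take
$\gamma=\gamma(\kappa,-\rho/h)$. The computation in Lemma \ref{frames}(1) shows that
$\|f\circ\gamma\|\ll PS$ and that every vector counted has norm $O(P^2T)$. Insert a
redundant smooth cutoff at this scale. Then apply Lemma \ref{delta}, with $P^2T$ and
$P^2$ in place of $T$ and $P$, to the sublattices of $\Lambda$ defined by $d\mid\bt$
and $k\mid g$. Their covolume is $O(P^CS)$, and their determinant has squarefree
part $\sqf(D(\bs))$. By \eqref{sf}, the error terms add up to
\[
\ll P^CB^\eps\cdot\kappa S\cdot T^{3/2}S^{1/2}\cdot S=P^CB^{1+\eps}(S/T)^{1/2}.
\]

Put $y=h/(\kappa S)$. The real factor in the main terms is
$T^2S^{-1}\upsilon(Py)\Phi(\bs/S,y)$, where $\Phi(\bs,y)$ is the Leray integral of $W$
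over the fibre of $\mathcal{T}(\R)$ above $\bs$ and $h=y$. The function $\Phi$ is
continuous for $y\ne0$, and its derivatives in $y$ of order at most $10$ are
$O(P^C)$ for $|y|\gg1/P$. Both facts follow on taking $\by=y\bt$ as a variable,
since $z^2-Q_2(\by)$ is non-degenerate. Moreover,
\begin{equation}\label{Phi}
\Phi(\bs,y)\ll|y|^{-1/2}.
\end{equation}
To prove this we may assume that $y$ is small, so that $|g|\asymp1$. The measure is
$dg\,d\bt/|2z|$. By (B), either $|z|\gg1$, or $z^2$ has a derivative of size
$\gg|y|$ in a fixed direction of the $\bt$-plane. This gives \eqref{Phi}.

We now drop the restrictions $d,k\le P$ in the main terms. By Lemma \ref{local}, a
prime dividing $dk$ contributes a factor $O(1/p)$, and a factor $O(p^{-2})$ unless it
divides $hQ_1(\bs)D(\bs)$. Rankin's trick and \eqref{Phi} bound the total cost by
$O(B^{1+\eps}P^{-1/2})$. Summing over $d$, $k$ and $\rho$ leaves the main term
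\[
\frac{T^2}S\sum_{\bs\ \mathrm{admissible}}\ \sum_{h\ne0}\beta(\bs,h)\,
\upsilon\Big(\frac{Ph}{\kappa S}\Big)\Phi\Big(\frac\bs S,\frac h{\kappa S}\Big).
\]

\emph{Step 4: summation.} Apply Mellin inversion to the sum over $h$ of each sign,
and move the contour in \eqref{series} to $\Re\xi=3/4$. By \eqref{fourth}, the main
term equals
\[
\kappa T^2\sum_{\bs\ \mathrm{admissible}}\fS(\bs)
\int_\R\upsilon(Py)\Phi(\bs/S,y)\,dy+O\big(P^CB^{1+\eps}(\kappa S)^{-1/4}\big).
\]
By \eqref{Phi}, removing $\upsilon$ costs $O(B^{1+\eps}P^{-1/2})$, and
$\Psi(\bs)=\int\Phi(\bs,y)\,dy$ is continuous. Its integral is $J(W)$. All the error
terms are $o(B)$ by our choice of $P$, so Lemma \ref{mean} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $S$ and $T$ run over the powers of $2$, and let $N_{S,T}(B)$ be the contribution
to $N(B)$ of the points with $|\bs|\sim S$ and $|\bt|\sim T$. Since $gh\ne0$, it
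vanishes unless $S^2T\ll B$ and $ST^2\ll B$. Theorem \ref{upper} gives
$N_{S,T}(B)\ll B$ in every case.

Call $(S,T)$ \emph{good} if each of
\[
S,\qquad T,\qquad\max(S/T,T/S),\qquad B/(S^2T),\qquad B/(ST^2)
\]
is at least $B^\eta$. For large $B$, the pairs that are not good contribute
$O(\eta B(\log B)^2)$, with a constant independent of $\eta$. By \eqref{polygon}, the
number of good pairs is $(1/6+O(\eta))(\log B/\log2)^2$.

Let $(S,T)$ be good. The hypotheses are symmetric, so we may assume that $S<T$.
Then $8N_{S,T}(B)$ is the sum $N_W$, with $W$ replaced by the indicator function of
the region $\Omega$ in \eqref{Omega}. The part of $\Omega$ where $|(g,h)|\le\delta$
has measure $O(\delta)$, and it accounts for $O(\delta B)$ points by
Theorem \ref{upper}. The rest of $\Omega$ has boundary of measure zero, so we can
approximate its indicator function from above and below by smooth weights.
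Proposition \ref{prop} and section \ref{torsor} give
\[
N_{S,T}(B)=\Big((\log2)^2\,\omega_\infty\prod_p\sigma_p+o(1)\Big)B,
\]
uniformly over good pairs. Therefore
\[
N(B)=\big(c+O(\eta)+o(1)\big)B(\log B)^2 .
\]
Letting $\eta$ tend to $0$ proves Theorem \ref{main}.

\end{document}
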